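\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[The dual of Brown representability]{The dual of Brown representability for Grothendieck categories, and its failure for well generated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\la}{\longrightarrow}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ab}{\mathcal{A}b}
\newcommand{\opp}{^{o}}
\newcommand{\Der}[1]{\mathbf{D}({#1})}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ima}{im}
\DeclareMathOperator{\coker}{coker}
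\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ho}{H}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We prove that the dual of the derived category of every Grothendieck category satisfies Brown
representability, with no assumption of left--completeness. The same holds for every well generated
triangulated category whose nonzero objects are detected by a homology theory. On the other hand, we
construct in ZFC a well generated triangulated category whose dual does not satisfy Brown
representability. This answers a question of Neeman in the negative.
\end{abstract}

\maketitle

\section*{Introduction}

Most adjoint functors between large triangulated categories are obtained from a representability
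theorem. Right adjoints come from Brown representability, which holds in every well generated category
\cite{N}. Left adjoints come from the dual statement, that every product preserving homological functor
to abelian groups is representable. This is true for compactly generated categories \cite{N,KB}.
Neeman's book left open whether it is true for all well generated categories. As far as we know, the
question has remained open even for derived categories of Grothendieck categories. In this paper we
show that the answer is positive for these derived categories and negative in general.

The closest earlier work is due to Modoi. He proved in \cite{M} that $\Der\A\opp$ satisfies Brown
representability if $\A$ is a complete abelian category with an injective cogenerator and $\Der\A$ is
left--complete. The proof writes every object as the homotopy limit of a tower built from products of
a fixed set of objects, and then applies the criterion of \cite{MD}. Other criteria and applications
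appear in \cite{MK,MC,MW} and, in terms of $0$-cocompact objects, in \cite{OPS}. Left--completeness
is a real restriction: it fails for representations of the additive group in positive characteristic
\cite{NN}. We do not resolve the objects of the category at all. Instead we attach to a functor $F$
certain groups of morphisms, and show that $F$ is representable as soon as the cardinalities of these
groups are bounded. A homology theory with values in a Grothendieck category provides the bound.

The counterexample is a localization of the derived category of a ring, and it has no cogenerating set.
It satisfies Brown representability while its dual does not, which also settles the problem, raised in
the introduction of \cite{M}, of separating these two properties. We add two results on the sharpness
of our statements. The counterexample is $\aleph_{\omega+1}$-compactly generated; under a large cardinal
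hypothesis we show that no smaller cardinal is possible for an algebraic category. Finally, outside
Grothendieck categories left--completeness cannot simply be deleted from the theorem of \cite{M}: without
it the derived category may fail to have small hom--sets.

\section{The main results}

We first fix the terminology. We work in ZFC, and categories have small hom--sets, except possibly the
derived categories in Theorem \ref{large} and its proof. Let $\T$ be a triangulated category with
suspension $[1]$. A functor from $\T$ to an abelian category is {\em homological} if it takes triangles
to long exact sequences. We say that {\em $\T\opp$ satisfies Brown representability} if $\T$ has
products and every product preserving homological functor $\T\to\Ab$ is isomorphic to $\T(X,-)$ for some
$X$. The {\em fibre} of a morphism $f\colon X\to Y$ is the first term of a triangle
$W\to X\stackrel{f}\to Y\to W[1]$. The homotopy limit of a tower $X_0\leftarrow X_1\leftarrow\cdots$ is
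the fibre of $1-\mathit{shift}\colon\prod X_n\to\prod X_n$, and homotopy colimits are defined dually. For
a set of objects $\CS$, we write $\Loc(\CS)$ for the localizing subcategory generated by $\CS$, and
\[\CS^\perp=\{X\mid\T(S,X[i])=0\text{ for all }S\in\CS,\ i\in\Z\}.\]

A triangulated category is {\em well generated} if it is $\alpha$-compactly generated for some regular
cardinal $\alpha$. We use the following properties of an $\alpha$-compactly generated category $\T$; see
\cite[Chapters 4, 8 and 9]{N} and \cite{KL}.
\begin{itemize}
\item[(W1)] The $\alpha$-compact objects form an essentially small triangulated subcategory $\T^\alpha$,
closed under coproducts of fewer than $\alpha$ objects, and $\Loc(\T^\alpha)=\T$. Every map
$C\to\coprod_{i\in I}X_i$ with $C\in\T^\alpha$ factors through a coproduct of maps $C_i\to X_i$,
$i\in J$, where $J\subseteq I$, $|J|<\alpha$ and $C_i\in\T^\alpha$.
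\item[(W2)] Every cohomological functor to $\Ab$ taking coproducts to products is representable. In
particular $\T$ has products.
\item[(W3)] Let $\CS\subseteq\T^\alpha$ be a set. The inclusion of $\CS^\perp$ has a left adjoint, which
identifies $\CS^\perp$ with $\T/\Loc(\CS)$, and this category is $\alpha$-compactly generated. Every map
from an object of $\T^\alpha$ to an object of $\Loc(\CS)$ factors through an object of
$\T^\alpha\cap\Loc(\CS)$.
\end{itemize}

Our positive result is the following.

\begin{thm}\label{main}
Let $\T$ be a well generated triangulated category. Suppose that there is a coproduct preserving
homological functor $H\colon\T\to\A$ to a Grothendieck category, such that $H(X[n])=0$ for all $n\in\Z$
implies $X=0$. Then $\T\opp$ satisfies Brown representability.
\end{thm}

We record its consequences before giving the proof.

\begin{cor}\label{groth}
For every Grothendieck category $\A$, the category $\Der\A\opp$ satisfies Brown representability. Hence
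a triangulated functor from $\Der\A$ to a triangulated category has a left adjoint if and only if it
preserves products.
\end{cor}

\begin{proof}
The category $\Der\A$ is well generated by \cite{NS}, and Theorem \ref{main} applies to
$H=\Ho^0$. If $\Phi\colon\Der\A\to\T$ is triangulated and preserves products, then the objects
representing the functors $\T(Y,\Phi(-))$ define a left adjoint.
\end{proof}

\begin{rem}
Corollary \ref{groth} applies to quasi--coherent sheaves on an arbitrary scheme, which form a
Grothendieck category by a theorem of Gabber. In \cite{M} the scheme was quasi--compact and separated.
It also applies to sheaves of modules on any ringed space or small ringed site, and to representations
of any affine group scheme over a field, including the non--left--complete examples of \cite{NN}.
\end{rem}

\begin{cor}\label{bousfield}
Let $H$ be any coproduct preserving homological functor from a well generated category $\T$ to a
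Grothendieck category, and let $\mathcal N$ consist of the objects $X$ with $H(X[n])=0$ for all $n$. Then
$(\T/\mathcal N)\opp$ satisfies Brown representability. In particular this holds for the category of
$E$-local spectra, for every spectrum $E$.
\end{cor}

\begin{proof}
The subcategory $\mathcal N$ is generated by a set and $\T/\mathcal N$ is well generated
\cite[Section 7]{KL}. The functor induced by $H$ on the quotient satisfies the hypothesis of
Theorem \ref{main}.
\end{proof}

The hypothesis on $H$ cannot be omitted from Theorem \ref{main}.

\begin{thm}\label{counter}
For every field $k$ there are a $k$-algebra $\Lambda$ and a $\Lambda$-module $N$ such that
$\T=N^\perp\simeq\Der\Lambda/\Loc(N)$ is $\aleph_{\omega+1}$-compactly generated and has the following
properties.
\begin{itemize}
\item[{\rm (1)}] For every set $\mathcal X$ of objects of $\T$ there is a nonzero $G\in\T$ such that
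$\T(G,X[i])=0$ for all $X\in\mathcal X$ and $i\in\Z$.
\item[{\rm (2)}] $\T\opp$ does not satisfy Brown representability.
\end{itemize}
\end{thm}

\begin{rem}
By (1), the colocalizing subcategory $N^\perp$ of $\Der\Lambda$ is not generated by a set of objects.
Also, the singly generated localizing subcategory $\Loc(N)$ is not the left orthogonal of any set of
objects.
\end{rem}

The infinite regular cardinals below $\aleph_{\omega+1}$ are the $\aleph_n$ with $n\in\N$. So, if its
hypothesis is consistent, the next theorem shows that ZFC cannot provide an algebraic counterexample with
a smaller cardinal. It is our only conditional result, and we do not know whether it holds in ZFC.

\begin{thm}\label{optimal}
Assume that there is a proper class of strongly compact cardinals. If $\T$ is an algebraic
$\aleph_n$-compactly generated triangulated category, with $n\in\N$, then $\T\opp$ satisfies Brown
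representability.
\end{thm}

The theorem of \cite{M} also covers some abelian categories which are not Grothendieck, and it includes
the assertion that $\Der\A$ has small hom--sets. Corollary \ref{groth} says nothing about these
categories. The last theorem shows that for them some extra hypothesis is necessary.

\begin{thm}\label{large}
There is a complete abelian category $\A$ with an injective cogenerator such that $\Der\A$ does not have
small hom--sets.
\end{thm}

\section{Proof of Theorem \ref{main}}

The first ingredient is a representability criterion for a single functor. It plays the role which the
solution set theorem of Heller \cite{H} plays in \cite{MD}. Let $\T$ be a triangulated category with
products, and fix a product preserving homological functor $F\colon\T\to\Ab$.

A {\em pair} is an object of the category of elements of $F$, that is $\bx=(X,x)$ with $x\in F(X)$. A
morphism of pairs $\bx'\to\bx$ is a map $f\colon X'\to X$ with $F(f)(x')=x$. We write $\bx'\geq\bx$ if
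there is such a morphism. We always denote the underlying object of a pair by the corresponding capital
letter.

\begin{lem}\label{weak}
Every set of pairs has a product. Moreover:
\begin{itemize}
\item[{\rm (1)}] For every set of morphisms $f_i\colon\bx_i\to\bx$ there are morphisms
$w\colon\bw\to\bx$ and $w_i\colon\bw\to\bx_i$ with $f_iw_i=w$ for all $i$.
\item[{\rm (2)}] For all $f,g\colon\bx'\to\bx$ there is $w\colon\bw\to\bx'$ with $fw=gw$.
\item[{\rm (3)}] For every tower of pairs $\bx_0\leftarrow\bx_1\leftarrow\cdots$ there is an element of
$F(\holim X_n)$ which maps to $x_n$ for all $n$.
\end{itemize}
\end{lem}

\begin{proof}
Products exist because $F$ preserves products. If $(P,p)$ is a pair and $\phi\colon P\to P'$ satisfies
$F(\phi)(p)=0$, then $p$ lifts to the fibre of $\phi$. For (1) apply this to the map
$X\times\prod_iX_i\to\prod_iX$ with components $f_i\mathrm{pr}_i-\mathrm{pr}_X$, for (2) to $f-g$, and
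for (3) to $1-\mathit{shift}$.
\end{proof}

Let $\bx$ be a pair. Call a map $c\colon C\to X$ in $\T$ {\em persistent} if it factors through every
morphism of pairs with target $\bx$. The persistent maps form a subgroup $P_\bx(C)$ of $\T(C,X)$. They
are closed under precomposition, and a map from a coproduct is persistent if its components are.

\begin{lem}\label{pers}
Let $\bx$ be a pair.
\begin{itemize}
\item[{\rm (1)}] For every set of objects $\C$ there is a morphism $f\colon\bx'\to\bx$ such that
$f\circ\T(C,X')=P_\bx(C)$ for all $C\in\C$.
\item[{\rm (2)}] For every $f\colon\bx'\to\bx$ and every $C$ we have $f\circ P_{\bx'}(C)=P_\bx(C)$.
\item[{\rm (3)}] If $f,g\colon\bx'\to\bx$ and $c\in P_{\bx'}(C)$, then $fc=gc$.
\end{itemize}
\end{lem}

\begin{proof}
(1) For each non--persistent $C\to X$ with $C\in\C$, choose a morphism of pairs through which it does not
factor. Apply Lemma \ref{weak}(1) to this set of morphisms.

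(2) Let $c'\in P_{\bx'}(C)$ and $g\colon\bx''\to\bx$. Lemma \ref{weak}(1) gives $w'\colon\bw\to\bx'$ and
$w''\colon\bw\to\bx''$ with $fw'=gw''$. Since $c'$ factors through $w'$, the map $fc'$ factors through
$g$. Thus $fc'$ is persistent. Conversely let $c\in P_\bx(C)$. By (1) there is $g\colon\bx''\to\bx'$ with
$g\circ\T(C,X'')=P_{\bx'}(C)$. We may write $c=fgd$, and $gd$ is persistent.

(3) This follows from Lemma \ref{weak}(2).
\end{proof}

\begin{prop}\label{criterion}
Let $G\cong G[1]$ be an object such that $\T(G,X)=0$ implies $X=0$. If there is an infinite cardinal
$\mu$ with $|P_\bx(G)|\leq\mu$ for all pairs $\bx$, then $F$ is representable.
\end{prop}

\begin{proof}
By Lemma \ref{pers}, for $\bx'\geq\bx$ there is a canonical surjection $P_{\bx'}(G)\to P_\bx(G)$, and
these surjections are compatible with composition. We claim that for some $\bx_0$ the map
$P_\bx(G)\to P_{\bx_0}(G)$ is bijective whenever $\bx\geq\bx_0$. Otherwise, using products at limit
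steps, we could construct an increasing chain $(\bx_\beta)_{\beta\leq\mu^+}$ in which no map
$P_{\bx_{\beta+1}}(G)\to P_{\bx_\beta}(G)$ is injective. The kernels of the maps
$P_{\bx_{\mu^+}}(G)\to P_{\bx_\beta}(G)$ would form a strictly decreasing chain of length $\mu^+$ in a
group of cardinality at most $\mu$, which is absurd.

Call a pair $\by$ {\em good} if $\by\geq\bx_0$ and $P_\by(G)=\T(G,Y)$. A morphism between good pairs
induces a bijection on $\T(G,-)$, so it is an isomorphism.

For every pair $\bz$ there is a good pair $\by\geq\bz$. Indeed, put $\by_0=\bz\times\bx_0$, and use
Lemma \ref{pers}(1) to choose $\by_{n+1}\to\by_n$ mapping $\T(G,Y_{n+1})$ onto $P_{\by_n}(G)$. Let $\by$
be a pair as in Lemma \ref{weak}(3), with $Y=\holim Y_n$. In the tower of groups $\T(G,Y_n)$, the
subtower $P_{\by_n}(G)$ has bijective transition maps and the quotient tower has zero transition maps.
Hence $\varprojlim^1$ vanishes and the limit is $P_{\by_0}(G)$. As $G\cong G[1]$, the triangle defining
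$Y$ shows that $\T(G,Y)$ maps isomorphically onto $P_{\by_0}(G)$. The subgroup $P_\by(G)$ already maps
onto $P_{\by_0}(G)$, so $\by$ is good.

Fix a good pair $\by=(Y,y)$ and consider the natural transformation $\T(Y,-)\to F$ given by $y$. For any
pair $\bz$ choose a good $\by'\geq\by\times\bz$. Then $\by\cong\by'\geq\bz$, so the transformation is
surjective. Suppose that $f\colon Y\to Z$ satisfies $F(f)(y)=0$. The fibre of $f$ gives a morphism
$w\colon\bw\to\by$ with $fw=0$. For a good $\by'\geq\bw$ the composite $\by'\to\bw\to\by$ is invertible,
so $f=0$. Therefore $F\cong\T(Y,-)$.
\end{proof}

The second ingredient is a bound for the groups $P_\bx(G)$. From now on $\T$ and $H$ are as in
Theorem \ref{main}. Replacing $H$ by $\coprod_{n\in\Z}H(-[n])$, we may assume that $H$ reflects
isomorphisms. The next lemma is standard, compare \cite[Section 6]{KL}.

\begin{lem}\label{gen}
There is an object $G\cong G[1]$ such that $\T(G,X)=0$ implies $X=0$, and such that for every $X$ and
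every $d\colon C\to X$ we have
\[H(X)=\sum_{g\colon G\to X}\ima H(g),\qquad \ker H(d)=\sum_{g\colon G\to C,\ dg=0}\ima H(g).\]
\end{lem}

\begin{proof}
Let $\T$ be $\alpha$-compactly generated, and let $G$ be the coproduct of a skeleton of $\T^\alpha$. Let
$H'(X)$ be the colimit of the objects $H(C)$ over all maps $C\to X$ with $C\in\T^\alpha$. A homological
functor from an essentially small triangulated category to a Grothendieck category extends to an exact
colimit preserving functor on its module category \cite[Lemma 2.2]{KS}. Applied to $H|_{\T^\alpha}$, this
shows that $H'$ is homological. The natural map $H'\to H$ is invertible on $\T^\alpha$.

By (W1), the map $\coprod H'(X_i)\to H'(\coprod X_i)$ is always an epimorphism. If all
$H'(X_i)\to H(X_i)$ are invertible, then its composite with $H'(\coprod X_i)\to H(\coprod X_i)$ is
invertible, and hence both maps are. So the objects on all of whose shifts $H'\to H$ is invertible form a
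localizing subcategory, and $H'\cong H$. This gives the first formula. The second is the first one
applied to the fibre of $d$.
\end{proof}

Fix such a $G$. For a pair $\bx$ put
\[N_\bx=\sum_{g\in P_\bx(G)}\ima H(g)\subseteq H(X).\]
By Lemma \ref{gen}, $\ima H(c)\subseteq N_\bx$ for every persistent $c\colon C\to X$. By
Lemma \ref{pers}(2), every morphism $\bx'\to\bx$ maps $N_{\bx'}$ onto $N_\bx$.

\begin{lem}\label{base}
There is a pair $\bx_1$ such that, for every $\bx\geq\bx_1$, every morphism $\bx'\to\bx$ induces an
isomorphism $N_{\bx'}\to N_\bx$.
\end{lem}

\begin{proof}
Let $Q$ be an injective cogenerator of $\A$. By (W2) there are an object $E$ and a map
$\epsilon\colon H(E)\to Q$ such that $\psi\mapsto\epsilon H(\psi)$ is an isomorphism
$\T(-,E)\to\A(H(-),Q)$. Let $\bx_1$ be the product of all pairs $(E,e)$ with $e\in F(E)$, and let $p_e$ be
its projections. It suffices to show that $H(f)$ is a monomorphism on $N_\bx$ for every
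$f\colon\bx\to\bx_1$.

Any map $H(X)\to Q$ has the form $\epsilon H(\psi)$. Put $e=F(\psi)(x)$. Both $\psi$ and $p_ef$ are
morphisms $\bx\to(E,e)$, so $H(\psi)$ and $H(p_e)H(f)$ agree on $N_\bx$ by Lemma \ref{pers}(3). Thus every
map $H(X)\to Q$ vanishes on $N_\bx\cap\ker H(f)$, and this subobject is zero.
\end{proof}

The following construction is in the spirit of Bousfield's cardinality argument \cite{Bo}. The point is
that the set $\Y(C)$ does not depend on $\bx$.

\begin{lem}\label{factor}
For every object $C$ there is a set of objects $\Y(C)$ with the following property. If $\bx\geq\bx_1$,
then every persistent $c\colon C\to X$ factors as $C\to Y\stackrel{e}\to X$, where $Y\in\Y(C)$, the map
$e$ is persistent, and $H(e)$ is a monomorphism.
\end{lem}

\begin{proof}
For an object $D$ and a subset $\Gamma\subseteq\T(G,D)$, complete the canonical map to a triangle
$G^{(\Gamma)}\to D\stackrel{u_\Gamma}\la D_\Gamma\to G^{(\Gamma)}[1]$. Then
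$\ker H(u_\Gamma)=\sum_{g\in\Gamma}\ima H(g)$. Up to isomorphism there is only a set of sequences
$C=C_0\to C_1\to\cdots$ in which each map has the form $u_\Gamma$. Let $\Y(C)$ be a set of representatives
of their homotopy colimits.

Let $\bx\geq\bx_1$. We first show that a persistent $c\colon D\to X$ can be written as $c=c'u_\Gamma$,
with $c'$ persistent and $\ker H(u_\Gamma)=\ker H(c)$. Choose $f\colon\bx'\to\bx$ as in
Lemma \ref{pers}(1) for the set of all $D_\Gamma$. By Lemma \ref{pers}(2), $c=fd$ with $d$ persistent.
Since $H(f)$ is a monomorphism on $N_{\bx'}$, we have $\ker H(d)=\ker H(c)$. Take
$\Gamma=\{g\mid dg=0\}$. Then $d=d'u_\Gamma$ for some $d'$, and $\ker H(u_\Gamma)=\ker H(d)$ by
Lemma \ref{gen}. The map $c'=fd'$ is persistent by the choice of $f$.

Starting from a persistent $c\colon C\to X$ and iterating, we obtain a sequence $C=C_0\to C_1\to\cdots$
and compatible maps $c_n\colon C_n\to X$, with $c_0=c$, such that $H(C_n)\to H(C_{n+1})$ annihilates
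$\ker H(c_n)$. They extend to a map $e\colon Y\to X$ from the homotopy colimit $Y\in\Y(C)$. Direct limits
in $\A$ are exact and $H$ preserves coproducts. Hence $H(Y)=\varinjlim H(C_n)$ and
$\ker H(e)=\varinjlim\ker H(c_n)=0$.

It remains to make $e$ persistent. Choose $f\colon\bx'\to\bx$ as in Lemma \ref{pers}(1) for the set
$\Y(C)$, and write $c=fd$ with $d$ persistent. The previous paragraph, applied to $\bx'$ and $d$, gives a
factorization $C\to Y\stackrel{e'}\to X'$ with $H(e')$ a monomorphism. Its image is the sum of the images
under $H$ of persistent maps, so it lies in $N_{\bx'}$. Therefore $e=fe'$ is persistent and $H(e)$ is a
monomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C=G^{(P_{\bx_1}(G))}$. The canonical map $C\to X_1$ is persistent, and its image under $H$ is
$N_{\bx_1}$. Let $\bx\geq\bx_1$. Lift this map to a persistent $c\colon C\to X$. Then $\ima H(c)=N_\bx$ by
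Lemma \ref{base}. So Lemma \ref{factor} gives a persistent $e\colon Y\to X$, with $Y\in\Y(C)$, such that
$H(e)$ is an isomorphism onto $N_\bx$.

Let $g\in P_\bx(G)$. The map $(e,g)\colon Y\oplus G\to X$ is persistent, so Lemma \ref{factor} factors it
as
\[Y\oplus G\stackrel{(u,v)}\la Y'\stackrel{e'}\la X,\]
where $H(e')$ is a monomorphism with image in $N_\bx$. Since $e'u=e$, the map $H(u)$ is invertible, and
hence so is $u$. Thus $g=eu^{-1}v$ factors through $e$. We conclude that
\[|P_\bx(G)|\leq\sup_{Y\in\Y(C)}|\T(G,Y)|.\]
The same bound holds for an arbitrary pair $\bx$, because $P_\bx(G)$ is a quotient of
$P_{\bx\times\bx_1}(G)$. Now Proposition \ref{criterion} applies.
\end{proof}

\section{Proof of Theorem \ref{counter}}

The construction combines two known devices. The modules $B_n^\kappa$ below are built on a tree in the
manner of Shelah's black box, see \cite{GT}. Tensor products of pieces of sizes
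$\aleph_0,\aleph_1,\dots$ were used by Aoki \cite{Ao} and Zelich \cite{Z} to obtain faithfully flat maps
which are not descendable.

All tensor products are over $k$, and modules are left modules. A {\em pointed} module is a module with a
chosen element, or equivalently with a map from the ring. For $n\in\N$ let
\[R_n=k\langle t_s\mid s<\omega_n\rangle\]
be the free algebra, pointed by $1$. Let $U_n$ be the $R_n$-module with generators $u,z$ and relations
$t_sz=u$ for all $s<\omega_n$, pointed by $u$. The $t_s$ are a basis of a free left ideal, so $U_n$ has a
free resolution
\[K_n=\bigl(0\to R_n^{(\omega_n)}\to R_n^2\to0\bigr).\]

Let $\kappa$ be an infinite cardinal and put $\Delta=\{(\alpha,\beta)\mid\alpha<\beta<\kappa\}$. Let $F_n$
be the free $R_n$-module on an element $b$ and elements $x_{\tau,\alpha}$, where $\tau$ is a sequence in
$\Delta$ of length less than $\omega_n$ and $\alpha<\kappa$. Define
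\[B_n^\kappa=F_n\oplus\bigoplus_{\eta\colon\omega_n\to\Delta}kz_\eta,\]
and extend the action of $R_n$ on $F_n$ by
\[t_sz_\eta=b+x_{\eta|s,\alpha}-x_{\eta|s,\beta},\qquad\text{where }\eta(s)=(\alpha,\beta).\]
We point $B_n^\kappa$ by $b$. For $\kappa\leq\mu$ we have $B_n^\kappa\subseteq B_n^\mu$.

\begin{lem}\label{tree}
The modules $B_n^\kappa$ have the following properties.
\begin{itemize}
\item[{\rm (1)}] If $W\subseteq B_n^\kappa$ is a vector subspace of dimension less than $\aleph_n$, then
$t_s-t_0$ is injective on $W$ for some $s<\omega_n$.
\item[{\rm (2)}] If $f\colon B_n^\kappa\to M$ is a homomorphism and $|M|<\kappa$, then there is a
homomorphism $U_n\to M$ sending $u$ to $f(b)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The elements of $W$ involve fewer than $\aleph_n$ sequences $\eta$. As $\aleph_n$ is regular, there
is $0<s<\omega_n$ such that their restrictions $\eta|s$ are pairwise distinct. Suppose that $t_s-t_0$
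annihilates $y+\sum c_\eta z_\eta\in W$, where $y\in F_n$. The coordinates of $(t_s-t_0)y$ in the free
module $F_n$ have no constant term. If $\eta(s)=(\alpha,\beta)$, the coordinate of
$(t_s-t_0)\sum c_\eta z_\eta$ at $x_{\eta|s,\alpha}$ is $c_\eta$. Hence all $c_\eta$ vanish. Then $y=0$,
since $R_n$ is a domain.

(2) Define $\eta$ recursively. Given $\eta|s$, choose $\eta(s)=(\alpha,\beta)$ such that
$f(x_{\eta|s,\alpha})=f(x_{\eta|s,\beta})$; this is possible because $|M|<\kappa$. Then
$t_sf(z_\eta)=f(b)$ for all $s$.
\end{proof}

For pointed $R_n$-modules $M_n$, $n\in\N$, write $M_{<n}=M_0\otimes\cdots\otimes M_{n-1}$, with
$M_{<0}=k$. Write $M_{\geq n}$ for the direct limit of the spaces $M_n\otimes\cdots\otimes M_m$ along the
maps which insert the base points, and put $M_{>n}=M_{\geq n+1}$. In particular we have an algebra and
pointed modules over it,
\[R=R_{\geq0},\qquad U=U_{\geq0},\qquad B^\kappa=B^\kappa_{\geq0}.\]
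The base point $b\colon R\to B^\kappa$ is nonzero. The module $U$ is the direct limit of the $R$-modules
$\widetilde U_n=U_{<n}\otimes R_{\geq n}$, where $\widetilde U_0=R$. So it is their homotopy colimit in
$\Der R$, and for every complex $X$ there is an exact sequence
\begin{equation}\label{milnor}
0\to{\varprojlim}^1\Der R(\widetilde U_n,X[-1])\to\Der R(U,X)\to\varprojlim\Der R(\widetilde U_n,X)\to0.
\end{equation}

\begin{prop}\label{local}
For every $\kappa$ and every vector space $V$, the $R$-module $B^\kappa\otimes V$ belongs to
$U^\perp\subseteq\Der R$.
\end{prop}

\begin{proof}
We omit the superscript $\kappa$. We prove by induction on $n$ that
\begin{equation}\label{depth}
\Ext^i_{R_{<n}}(U_{<n},B_{<n}\otimes V)=0\quad\text{for all }V\text{ and all }i\neq n.
\end{equation}
The case $n=0$ is trivial. The complex $K_{<n}=K_0\otimes\cdots\otimes K_{n-1}$ is a free resolution of
$U_{<n}$ of length $n$, whose terms have rank less than $\aleph_n$. Put
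\[C_n(V)=\Hom_{R_{<n}}(K_{<n},B_{<n}\otimes V),\qquad E_n(V)=\Ho^n(C_n(V)).\]
These are $k$-linear functors of $V$. A cochain in $C_n(V)$ is a family of fewer than $\aleph_n$ elements
of $B_{<n}\otimes V$. Therefore every element of $E_n(V)$ comes from $E_n(V')$ for a subspace
$V'\subseteq V$ of dimension less than $\aleph_n$.

Assume \eqref{depth} for $n$. Then $C_n(B_n\otimes V)$ is a bounded complex of $R_n$-modules whose only
cohomology is $M=E_n(B_n\otimes V)$, in degree $n$. We have
$C_{n+1}(V)\cong\Hom_{R_n}(K_n,C_n(B_n\otimes V))$, whence
\[\Ho^i(C_{n+1}(V))\cong\Ext^{i-n}_{R_n}(U_n,M).\]
As $U_n$ has projective dimension at most one, we only need to show that $\Hom_{R_n}(U_n,M)=0$.

Let $m\in M$ be the image of $z$ under a homomorphism. Then $(t_s-t_0)m=0$ for all $s$. There are a
subspace $\iota\colon W\to B_n$ of dimension less than $\aleph_n$ and an element $m'\in E_n(W\otimes V)$
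such that $m=E_n(\iota\otimes1)(m')$. By Lemma \ref{tree}(1), some $(t_s-t_0)\iota$ is injective, so it is
a split monomorphism of vector spaces. Hence $E_n((t_s-t_0)\iota\otimes1)$ is injective. It annihilates
$m'$, so $m'=0$ and $m=0$. Since $z$ generates $U_n$, this proves \eqref{depth}.

Finally,
\[\Der R(\widetilde U_n,(B\otimes V)[i])\cong
\Ext^i_{R_{<n}}(U_{<n},B_{<n}\otimes(B_{\geq n}\otimes V))\]
vanishes for $n>i$, and the proposition follows from \eqref{milnor}.
\end{proof}

\begin{prop}\label{kill}
Let $X\in U^\perp$. For all sufficiently large $\kappa$, the map
$b^*\colon\Der R(B^\kappa,X)\to\Der R(R,X)$ is zero.
\end{prop}

\begin{proof}
Call a map $f\colon\widetilde U_n\to X$ in $\Der R$ {\em strong} if it factors through
$\widetilde U_n\to U_{<n}\otimes B^\kappa_{\geq n}$ for every $\kappa$. If the factorization exists for
one cardinal, it exists for all smaller ones. The maps $\widetilde U_n\to X$, $n\in\N$, form a set.
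Hence there is a cardinal $\kappa$ such that, for every $n$, each map $\widetilde U_n\to X$ which factors
through $U_{<n}\otimes B^\kappa_{\geq n}$ is strong. Fix such a $\kappa$. It suffices to show that every
strong map $R\to X$ is zero.

We claim that a strong $f\colon\widetilde U_n\to X$ extends to a strong map $\widetilde U_{n+1}\to X$.
Consider the functor
\[h(M)=\Der R(U_{<n}\otimes M\otimes B^\kappa_{>n},X),\qquad M\in\Der{R_n}.\]
It is cohomological and takes coproducts to products. The group $h(R_n)$ is an $R_n$-module, and for
modules $M$ there is a natural map
\[\rho_M\colon h(M)\to\Hom_{R_n}(M,h(R_n)),\]
which is bijective for free $M$. The triangle given by the resolution $K_n$ shows that $\rho_{U_n}$ is
surjective.

Choose $\mu\geq\kappa$ with $\mu>|h(R_n)|$. Since $f$ is strong, it extends to
$U_{<n}\otimes B^\mu_{\geq n}$, and by restriction to an element $g\in h(B_n^\mu)$. Apply
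Lemma \ref{tree}(2) to $\rho(g)\colon B_n^\mu\to h(R_n)$. Using the surjectivity of $\rho_{U_n}$, we find
$g'\in h(U_n)$ with $u^*g'=b^*g$ in $h(R_n)$. Thus $g'\colon U_{<n+1}\otimes B^\kappa_{\geq n+1}\to X$
extends $f$. Its restriction to $\widetilde U_{n+1}$ is strong by the choice of $\kappa$. This proves the
claim.

Consequently a strong map $R\to X$ extends to an element of $\varprojlim\Der R(\widetilde U_n,X)$. This
limit is zero by \eqref{milnor}, because $X\in U^\perp$.
\end{proof}

Proposition \ref{kill} annihilates one element. To annihilate all maps we take a countable tensor power.

\begin{proof}[Proof of Theorem \ref{counter}]
Let $\Lambda=R\otimes R\otimes\cdots$, with factors indexed by $j\in\N$. Let $U^{(j)}$ be the
$\Lambda$-module obtained by replacing the $j$-th factor with $U$. Put $N=\bigoplus_jU^{(j)}$ and
$\T=N^\perp$. Since $\Lambda$ is free over each of its factors, a complex lies in $\T$ exactly when its
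restriction to each factor lies in $U^\perp$. The module $N$ is built from $\aleph_\omega$ copies of
$\Lambda$ by means of the resolutions $K_{<n}$, countable homotopy colimits and a countable coproduct. So
it is $\aleph_{\omega+1}$-compact, and $\T$ is $\aleph_{\omega+1}$-compactly generated by (W3). Products
in $\T$ are those of $\Der\Lambda$.

(1) We choose cardinals $\kappa_0,\kappa_1,\dots$ recursively. Given the first $j$ of them, put
$M_j=B^{\kappa_0}\otimes\cdots\otimes B^{\kappa_{j-1}}$ and consider
\[\Phi_j\colon\Der R\to\Der\Lambda,\qquad Y\mapsto M_j\otimes Y\otimes R\otimes R\otimes\cdots.\]
This functor is triangulated and preserves coproducts, so it has a right adjoint $\Psi_j$. A free
resolution of $M_j$ over $R^{\otimes j}$ shows that $\Phi_j(U)\in\Loc(U^{(j)})$. Therefore
$\Psi_j(\T)\subseteq U^\perp$. By Proposition \ref{kill}, there is an infinite cardinal $\kappa_j$ such
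that
\[\Phi_j(b)\colon\Phi_j(R)\to\Phi_j(B^{\kappa_j})=\Phi_{j+1}(R)\]
induces zero on $\Der\Lambda(-,X[i])$ for all $X\in\mathcal X$ and $i\in\Z$. We take the least such
cardinal.

Let $G=B^{\kappa_0}\otimes B^{\kappa_1}\otimes\cdots$. It is a nonzero module, since all base points are
nonzero. Its restriction to the $j$-th factor of $\Lambda$ has the form $B^{\kappa_j}\otimes V$, so
$G\in\T$ by Proposition \ref{local}. Moreover $G$ is the homotopy colimit of the $\Phi_j(R)$, and the
towers $\Der\Lambda(\Phi_j(R),X[i])$ have zero transition maps. The analogue of \eqref{milnor} gives
$\T(G,X[i])=0$.

(2) We imitate the classical example of a continuous functor on groups which is not representable
\cite[Chapter V, \S6]{ML}. For an infinite cardinal $\theta$, the complexes in $\T$ of cardinality at most
$\theta$ form a set up to isomorphism. Let $G_\theta\neq0$ be the module constructed in (1) for this set.
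It is uniquely determined by $\theta$, so no global choice is involved. Put
\[F(X)=\prod_\theta\T(G_\theta,X).\]
For a given $X$ the factors with $\theta\geq|X|$ vanish, so $F(X)$ is an abelian group (formally, we take
the families whose support is a set). On any set of objects, $F$ agrees with the product of a set of
representable functors. Hence $F$ is homological and preserves products.

Suppose that $F\cong\T(Y,-)$. Each $\T(G_\theta,-)$ is a direct summand of $F$, so by Yoneda's lemma each
$G_\theta$ is a direct summand of $Y$. But $\T(G_\theta,Y)=0$ for $\theta\geq|Y|$, contradicting
$G_\theta\neq0$.
\end{proof}

\section{Proof of Theorem \ref{optimal}}

Here we verify the criterion of Modoi, which we recall.

\begin{lem}\label{cof}\cite[Theorem 8]{MD}
Let $\T$ be a triangulated category with products, and let $\mathcal Q$ be a set of objects closed under
shifts. Suppose that every object is the homotopy limit of a tower $0=Y_0\leftarrow Y_1\leftarrow\cdots$
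in which the fibre of each map is a direct summand of a product of objects of $\mathcal Q$. Then $\T\opp$
satisfies Brown representability.
\end{lem}

We may assume that $n\geq1$. Porta \cite{P} proves that an algebraic $\aleph_n$-compactly generated
category is the $\aleph_n$-continuous derived category of a small dg category $\C$. This is the quotient
of $\D=\Der\C$ by the localizing subcategory generated by a set $\CS$ of $\aleph_n$-compact objects, which
we may take to be closed under shifts. So we assume that $\T=\CS^\perp\subseteq\D$, and we denote by
$L\colon\D\to\T$ the left adjoint of the inclusion.

The ultrafilter argument in the next lemma adapts the one used for free modules in \cite{CS}.

\begin{lem}\label{ultra}
For every $E\in\D$ there is a cardinal $\kappa$ such that, for every nonempty set $I$, the object $L(E^I)$
is a direct summand of a product of objects $L(E^\nu)$ with $\nu<\kappa$.
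\end{lem}

\begin{proof}
Represent the objects of $\CS$ by cofibrant dg modules, and choose a regular cardinal $\mu$ such that they
are all $\mu$-presentable. Replace a dg module $M$ by the cone of the evaluation map
$\coprod_{S\in\CS,\,S\to M}S\to M$, and iterate $\mu$ times, taking unions at limit steps. This small
object argument defines a functor $\widetilde L$ on dg modules, not necessarily additive, which commutes
with $\mu$-filtered colimits and satisfies $\widetilde LM\cong LM$ in $\D$.

Put $M(I)=\widetilde L(E^I)$. A map of sets $\pi\colon I\to J$ induces a map of dg modules
$\pi^*\colon M(J)\to M(I)$. Choose an infinite cardinal $\theta\geq|E|$ with $\theta^{<\mu}=\theta$. The
dg module $E^I$ is the $\mu$-directed union of the $E^J$, where $J$ runs over the quotients of $I$ of
cardinality at most $\theta$. Hence every homogeneous element of $M(I)$ has the form $\pi^*y$ with
$\pi\colon I\to\theta$ and $y\in M(\theta)$.

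Let $\kappa$ be a strongly compact cardinal greater than $2^\theta$ and $|M(\theta)|$. On the set of
nonempty subsets $a\subseteq I$ with $|a|<\kappa$ there is a $\kappa$-complete ultrafilter such that every
$i\in I$ lies in almost all $a$. We construct a retraction $r$ of the restriction map
$M(I)\to\prod_aM(a)$. Given a homogeneous element $(m_a)$, write $m_a=\pi_a^*y_a$ with
$\pi_a\colon a\to\theta$ and $y_a\in M(\theta)$. By $\kappa$-completeness there are $y\in M(\theta)$ and
$\pi\colon I\to\theta$ such that $y_a=y$ for almost all $a$ and, for each $i$, $\pi_a(i)=\pi(i)$ for almost
all $a$. Put $r((m_a))=\pi^*y$.

To see that $r$ is well defined and additive, consider $l$ such families $(\pi_{j,a},y_{j,a})$, with
limits $(\pi_j,y_j)$, which satisfy a relation $\sum_j\pm\pi_{j,a}^*y_{j,a}=0$ for all $a$. The image of
$(\pi_{j,a})_j\colon a\to\theta^l$ is one and the same set $W$ for almost all $a$, because
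$2^\theta<\kappa$. For these $a$ the surjection $a\to W$ has a section, so $M(W)\to M(a)$ is injective.
Thus $\sum_j\pm p_j^*y_j=0$ in $M(W)$, where $p_j\colon W\to\theta$ are the projections. The map
$(\pi_j)_j$ sends $I$ into $W$, whence $\sum_j\pm\pi_j^*y_j=0$, as required.

The map $r$ commutes with the differential and with the action of $\C$, since all maps $\pi^*$ do.
Finally, the restriction of $\pi^*y$ is the family $((\pi|_a)^*y)_a$, and $r$ sends it back to $\pi^*y$.
\end{proof}

Recall that a map in $\D$ is a {\em phantom} if it induces zero on $\D(C,-)$ for every compact $C$.

\begin{lem}\label{phantom}
If $\phi\colon Z\to Z'$ is a composite of $n+1$ phantoms, then $\T(LC,L\phi)=0$ for every compact
$C\in\D$.
\end{lem}

\begin{proof}
We first recall why $\phi$ vanishes on every $\aleph_n$-compact object $C'$. Let $\D^c$ be the category of
compact objects. The restriction of $\D(-,C')$ to $\D^c$ is a flat module with at most $\aleph_{n-1}$
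generators and relations, so its projective dimension is at most $n$ \cite{J}. Therefore $C'$ is an
iterated extension of $n+1$ direct summands of coproducts of compact objects, and every composite of
$n+1$ phantoms vanishes on it \cite{Be}.

Now let $g\colon C\to LZ$. The cone of $Z\to LZ$ lies in $\Loc(\CS)$. By (W3), the composite map from $C$
to this cone factors through an $\aleph_n$-compact $K\in\Loc(\CS)$. Let $s\colon C'\to C$ be the fibre of
$C\to K$. Then $C'$ is $\aleph_n$-compact, $Ls$ is invertible, and $gs$ lifts to a map $f\colon C'\to Z$.
As $\phi f=0$, we get $L(\phi)gs=0$, and so $L(\phi)g=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
Let $E\in\D$ represent the functor
$\prod_C\Hom_\Z(\D(C,-),\mathbb Q/\Z)$, where $C$ runs over a skeleton of $\D^c$. For every $Z\in\D$, the
map from the fibre of $Z\to E^{\D(Z,E)}$ to $Z$ is a phantom. So, given $X\in\T$, we can construct
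triangles $X_{m+1}\to X_m\to E^{I_m}\to X_{m+1}[1]$ whose first maps are phantoms, with $X_0=X$. Let $Y_m$
be the cone of $X_m\to X$. The octahedral axiom arranges the triangles $X_m\to X\to Y_m\to X_m[1]$ into a
tower, in which $Y_0=0$ and the fibre of $Y_{m+1}\to Y_m$ is $E^{I_m}$.

Apply $L$, and let $C$ be compact. By Lemma \ref{phantom}, any $n+1$ consecutive maps in the tower
$\T(LC,LX_m)$ have zero composite. Hence the map from the constant tower $\T(LC,X)$ to the tower
$\T(LC,LY_m)$ induces isomorphisms on $\varprojlim$ and $\varprojlim^1$. It follows that a map
$X\to\holim LY_m$ lifting the maps $X\to LY_m$ induces a bijection on $\T(LC,-)$ for all compact $C$, and
so it is an isomorphism. By Lemma \ref{ultra}, we may apply Lemma \ref{cof} with $\mathcal Q$ the set of
shifts of the objects $L(E^\nu)$, $\nu<\kappa$.
\end{proof}

\section{Proof of Theorem \ref{large}}

Derived categories with large hom--classes are known from an example of Freyd, see \cite{CN}, but the
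abelian category in that example has neither a generator nor a cogenerator. We use a trivial extension in
the sense of \cite{FGR}. By duality, it is enough to construct a cocomplete abelian category $\B$ with a
projective generator such that $\Der\B$ does not have small hom--sets.

Let $k$ be a field and let $\Phi V=V^{**}$ be the double dual, an exact endofunctor of the category of
vector spaces. The objects of $\B$ are vector spaces $V$ with a linear map $a\colon\Phi V\to V$ such that
$a\circ\Phi a=0$. The morphisms are the linear maps commuting with $a$. This category is abelian, and the
forgetful functor is exact and faithful. It has a left adjoint, given by $V\oplus\Phi V$ with
$a(p,q)=(0,p)$. Thus the free object on $k$ is a projective generator. Coproducts of free objects exist
and every object is the cokernel of a map between free objects, so $\B$ is cocomplete.

We use twice the initial chain of an endofunctor $\Psi$, as in \cite{Ad}. This is the chain indexed by the
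ordinals which starts with $0\to\Psi0$, applies $\Psi$ at successor steps, and takes colimits at limit
steps.

First, let $(C_\alpha)$ be the initial chain of $V\mapsto k\oplus\Phi V$. Its maps are injective, and we
regard them as inclusions. We have $C_\alpha\neq C_{\alpha+1}$ for all $\alpha$, because
$\dim(k\oplus V^{**})>\dim V$ for every $V$.

Second, let $Z$ be a complex over $\B$, and put $\bar Z=\coker a$. The map $a$ induces
$\bar a\colon\Phi\bar Z\to Z$. On the category of complexes of vector spaces $T$ equipped with a map
$q\colon T\to\bar Z$, consider the endofunctor which sends $(T,q)$ to the cone of
$\bar a\circ\Phi q\colon\Phi T\to Z$, with the map to $\bar Z$ induced by $Z\to\bar Z$. Let
$(T_\beta Z,q_\beta)$ be its initial chain. It is functorial in $Z$. Since $\Phi$ and direct limits are
exact, induction on $\beta$ shows that $T_\beta$ preserves quasi--isomorphisms. So $\Ho^0T_\beta$ is a
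functor on $\Der\B$.

\begin{proof}[Proof of Theorem \ref{large}]
Regard $k$ as an object of $\B$ with $a=0$. Let $X$ be the complex with $k$ in every degree and zero
differential. Since $\bar k=k$, every $f\in\Der\B(X,k)$ determines linear forms
\[f_\beta=\Ho^0(q_\beta)\circ\Ho^0T_\beta(f)\colon\Ho^0T_\beta X\to k.\]
For each ordinal $\alpha$ we construct an $f$ such that $f_\beta=0$ for $\beta\leq\alpha$ and
$f_{\alpha+1}\neq0$. These morphisms are pairwise distinct, so $\Der\B(X,k)$ is not a set.

Choose a retraction $r\colon C_{\alpha+1}\to C_\alpha$, and let $\pi$ be the projection of
$C_{\alpha+1}=k\oplus\Phi C_\alpha$ onto $\Phi C_\alpha$. Let $X'$ be the complex which has
$C_{\alpha+1}\oplus\Phi C_\alpha$ in every degree, with
\[a(p,q)=(0,\Phi(r)p),\qquad d(c,\xi)=(0,\pi c).\]
The composites $a\circ\Phi a$, $d\circ a$, $a\circ\Phi d$ and $d\circ d$ vanish, so $X'$ is a complex over
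$\B$. Projection onto the summand $k$ of $C_{\alpha+1}$ is a quasi--isomorphism $\sigma\colon X'\to X$.
The complex $\bar X'$ has $C_{\alpha+1}$ in every degree and zero differential.

We claim that for $\beta\leq\alpha+1$ the map $q_\beta$ sends the cocycles of $T_\beta X'$ onto $C_\beta$,
in every degree. This is clear for $\beta=0$ and passes to limit ordinals. Assume it for some
$\beta\leq\alpha$. By the exactness of $\Phi$, the cocycles of $\Phi T_\beta X'$ map onto $\Phi C_\beta$.
From the definition of the cone, $c\in C_{\alpha+1}$ is then the image of a cocycle of $T_{\beta+1}X'$
exactly when $\pi c\in\Phi(r)(\Phi C_\beta)=\Phi C_\beta$. This means that
$c\in k\oplus\Phi C_\beta=C_{\beta+1}$, and the claim follows.

Choose a nonzero linear form on $C_{\alpha+1}$ which vanishes on $C_\alpha$. It defines a map of complexes
$\ell\colon X'\to k$ over $\B$. For $f=\ell\sigma^{-1}$ and $\beta\leq\alpha+1$, the image of $f_\beta$ is
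the image of $C_\beta$ under this form. Hence $f$ has the required property, and $\A=\B\opp$ proves the
theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} J. Ad\'amek, Free algebras and automata realizations in the language of categories,
Comment. Math. Univ. Carolin. {\bf15} (1974), 589--602.

\bibitem{Ao} K. Aoki, On cohomology of locally profinite sets, preprint, 2024.

\bibitem{Be} A. Beligiannis, Relative homological algebra and purity in triangulated categories,
J. Algebra {\bf227} (2000), 268--361.

\bibitem{Bo} A. K. Bousfield, The localization of spaces with respect to homology,
Topology {\bf14} (1975), 133--150.

\bibitem{CN} C. Casacuberta, A. Neeman, Brown representability does not come for free,
Math. Res. Lett. {\bf16} (2009); arXiv:0807.1872.

\bibitem{CS} M. Cort\'es-Izurdiaga, J. \v Saroch, The cotorsion pair generated by the Gorenstein
projective modules and $\lambda$-pure-injective modules, preprint, 2021.

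\bibitem{FGR} R. Fossum, P. Griffith, I. Reiten, {\em Trivial Extensions of Abelian Categories},
Lecture Notes in Math. 456, Springer, 1975.

\bibitem{GT} R. G\"obel, J. Trlifaj, {\em Approximations and Endomorphism Algebras of Modules},
de Gruyter, 2006.

\bibitem{H} A. Heller, On the representability of homotopy functors,
J. London Math. Soc. {\bf23} (1981), 551--562.

\bibitem{J} C. U. Jensen, {\em Les foncteurs d\'eriv\'es de $\varprojlim$ et leurs applications en
th\'eorie des modules}, Lecture Notes in Math. 254, Springer, 1972.

\bibitem{KS} H. Krause, Smashing subcategories and the telescope conjecture -- an algebraic approach,
Invent. Math. {\bf139} (2000), 99--133.

\bibitem{KB} H. Krause, A Brown representability theorem via coherent functors,
Topology {\bf41} (2002), 853--861.

\bibitem{KL} H. Krause, Localization theory for triangulated categories, in {\em Triangulated
Categories}, London Math. Soc. Lecture Note Ser. 375, Cambridge Univ. Press, 2010, 161--235.

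\bibitem{ML} S. Mac Lane, {\em Categories for the Working Mathematician}, Springer, 1971.

\bibitem{MD} G. C. Modoi, The dual of Brown representability for homotopy categories of complexes,
J. Algebra {\bf392} (2013); arXiv:1207.2113.

\bibitem{M} G. C. Modoi, The dual of Brown representability for some derived categories,
Ark. Mat. {\bf54} (2016); arXiv:1305.6028.

\bibitem{MK} G. C. Modoi, The dual of the homotopy category of projective modules satisfies Brown
representability, arXiv:1308.0113.

\bibitem{MC} G. C. Modoi, Constructing cogenerators in triangulated categories and Brown
representability, arXiv:1402.7211.

\bibitem{MW} G. C. Modoi, Weight structures cogenerated by weak cocompact objects, arXiv:1911.13266.

\bibitem{N} A. Neeman, {\em Triangulated Categories}, Ann. of Math. Stud. 148,
Princeton Univ. Press, 2001.

\bibitem{NS} A. Neeman, On the derived category of sheaves on a manifold,
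Doc. Math. {\bf6} (2001), 483--488.

\bibitem{NN} A. Neeman, Non-left-complete derived categories,
Math. Res. Lett. {\bf18} (2011), 827--832.

\bibitem{OPS} S. Oppermann, C. Psaroudakis, T. Stai, Partial Serre duality and cocompact objects,
arXiv:2104.12498.

\bibitem{P} M. Porta, The Popescu--Gabriel theorem for triangulated categories,
Adv. Math. {\bf225} (2010), 1669--1715.

\bibitem{Z} I. Zelich, Faithfully flat ring maps are not descendable, preprint, 2024.

\end{thebibliography}

\end{document}
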